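\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale={0.72,0.74}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbT}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathrm E}
\newcommand{\EQ}{\mathbb E_{\mathbb Q}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
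\newcommand{\cW}{\mathcal W}
\newcommand{\rme}{\mathrm e}
\newcommand{\bs}{\mathbf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Var}{\mathbb{V}ar}
\DeclareMathOperator{\Cov}{\mathbb{C}ov}
\DeclareMathOperator{\Lim}{Lim}

\begin{document}

\title{Noise sensitivity of directed polymers at fixed temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free energy of the 2D directed polymer is noise sensitive at every fixed temperature, for any bounded i.i.d.\ environment. Resampling an arbitrarily small fraction of the disorder makes its fluctuations asymptotically uncorrelated with, and independent of, the original ones. The same holds in any dimension if disorder is strong in all directions, as it is at low temperature for atomless laws.

For 2D polymers, noise sensitivity was known for the partition function in the critical window, where the disorder strength vanishes. Our proof verifies the criterion of Benjamini, Kalai and Schramm without finding the order of either the variance or the influences. It uses no exact formula and no assumption on the limit shape.
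\end{abstract}

\maketitle

\section{Introduction}

A function of many independent random variables is \emph{noise sensitive} when its value decorrelates as soon as a small fraction of the variables is resampled. Benjamini, Kalai and Schramm \cite{BKS} established this property for critical percolation, through a criterion based on influences, and they raised the question for first passage percolation. For directed polymers, the corresponding observable is the \emph{free energy} $\log Z_N$, which describes the height of a random interface in the KPZ class.

\smallskip

In space dimension two, much is known when the disorder strength $\beta=\beta_N$ vanishes like $1/\sqrt{\log N}$. Caravenna and Donadini \cite{CD} extended the BKS criterion to general variables and proved that averaged partition functions are noise sensitive in the critical window. They deduced that the scaling limit, the Stochastic Heat Flow of \cite{CSZ}, is independent of the white noise generated by the disorder. Gu and Tsai \cite{GT} showed that this limit is a black noise, and the logarithm of the partition function in the same window was recently analysed in \cite{KPZ}. See also \cite{GK} for noise sensitivity of solutions of the stochastic heat equation. At fixed $\beta$, however, the moments of $Z_N$ are carried by atypical environments, and computing them does not settle the question for $\log Z_N$.

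At fixed disorder strength, the closest result we know is that of Ahlberg, Hillairet and Toropova \cite{AHT}. They prove noise sensitivity for geometric last passage percolation, an exactly solvable model in space dimension one. Disorder chaos \cite{Ch,GH} is a related property of \emph{paths}, which does not by itself imply decorrelation of the free energy.

\smallskip

In this paper we prove that \emph{the free energy of the 2D directed polymer is noise sensitive for every fixed $\beta>0$}, also in the enhanced sense of \cite{CD} (see Theorem~\ref{th:ns}). The proof applies in any dimension $d$, provided disorder is strong in every direction.

The BKS criterion compares the sum of squared influences with the variance. For $d\ge2$ the order of neither quantity is known, and the classical lower bounds on the variance \cite{NP,P} diverge only for $d=1$. We therefore compare the two quantities directly (see Theorem~\ref{th:BKS}). If they were of the same order, a point visited by the polymer would look typical from the past alone, and also from the future alone. We show that this is incompatible with localisation.

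\smallskip

Our results are presented in Section~\ref{sec:main}, together with the strategy. Sections~\ref{sec:setting}--\ref{sec:rigid} contain the proofs.

\section{Main results}\label{sec:main}

\subsection{Our setting}

Let $\omega=(\omega(n,x))_{n\in\Z,\,x\in\Z^d}$ be i.i.d.\ random variables under $\bbP$, \emph{bounded and non-constant}. Fix $\beta>0$ and set
\[
\xi(n,x):=\rme^{\beta\omega(n,x)-\lambda(\beta)}\,,\qquad \lambda(\beta):=\log\bbE[\rme^{\beta\omega(0,0)}]\,.
\]
Let $S$ be the simple random walk on $\Z^d$ started at the origin, with expectation $\E$. We define
\[
Z_N:=\E\Big[\prod_{n=1}^N\xi(n,S_n)\Big]\,,\qquad F_N:=\log Z_N\,,\qquad
\sigma_N^2:=\Var[F_N]\,,\qquad \hat F_N:=\frac{F_N-\bbE[F_N]}{\sigma_N}\,.
\]
The \emph{polymer measure} $\mu=\mu_N^\omega$ has density $Z_N^{-1}\prod_{n=1}^N\xi(n,S_n)$ with respect to the walk. We write $\omega^\eps$ for the environment in which each variable is independently resampled with probability $\eps$.

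Given a probability $q$ on the $2d$ unit vectors, let $Z_N^q$ be the partition function of the walk with step law $q$, and let $p(q):=\lim_N\frac1N\bbE[\log Z_N^q]\le0$ (see \cite{Co}).

\begin{assumption}\label{ass}
Either $d\le2$, or $p(q)<0$ for every $q$.
\end{assumption}

\begin{example}[Low temperature]
In any dimension, Assumption~\ref{ass} holds if $\bbE[\xi\log\xi]>\log(2d)$. Indeed $p(q)\le\frac1\theta\log\{(2d)^{1-\theta}\bbE[\xi^\theta]\}$ for $\theta\in(0,1)$, by \eqref{eq:frac} below, and this is negative for $\theta$ close to $1$. The condition is met for all large $\beta$ if the disorder equals its essential supremum with probability less than $1/(2d)$.
\end{example}

\subsection{Noise sensitivity}

This is our main result.

\begin{theorem}[Enhanced noise sensitivity]\label{th:ns}
Let Assumption~\ref{ass} hold; for instance, let $d=2$ and let $\beta>0$ be arbitrary. Then, for every $\eps\in(0,1)$,
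\begin{equation}\label{eq:ns}
\lim_{N\to\infty}\frac{\Cov[F_N(\omega^\eps),F_N(\omega)]}{\Var[F_N]}=0\,.
\end{equation}
More generally, uniformly over $1$-Lipschitz functions $\varphi,\psi:\R\to\R$,
\begin{equation}\label{eq:ns+}
\lim_{N\to\infty}\Cov\big[\varphi(\hat F_N(\omega^\eps)),\,\psi(\hat F_N(\omega))\big]=0\,.
\end{equation}
\end{theorem}

As a consequence, the fluctuations of the free energy are asymptotically independent of any white noise obtained by rescaling the disorder, whatever the scaling. This is a fixed temperature counterpart of the independence results of \cite{CD,GT}.

\begin{corollary}[Independence from linear statistics]\label{cor}
Let Assumption~\ref{ass} hold, and let $X_N$ be any linear functions of $\omega$ with unit variance. Then $\Cov[\varphi(\hat F_N),\psi(X_N)]\to0$ for all Lipschitz functions $\varphi,\psi$.
\end{corollary}

\subsection{The BKS criterion}

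For $1\le n\le N$ set $\mu_n(x):=\mu(S_n=x)$, and define
\[
\bar\mu(n,x):=\bbE[\mu_n(x)]\,,\qquad \cW_N:=\sum_{n=1}^N\sum_{x\in\Z^d}\bar\mu(n,x)^2\,.
\]
Thus $\cW_N$ is the mean overlap of two polymers in independent environments. Up to constants, it is also the sum of the squared $L^1$ influences of $F_N$. We deduce Theorem~\ref{th:ns} from the next result.

\begin{theorem}[BKS criterion for the free energy]\label{th:BKS}
Under Assumption~\ref{ass},
\[
\lim_{N\to\infty}\frac{\cW_N}{\sigma_N^2}=0\,.
\]
\end{theorem}

Since $\cW_N\ge1/(2d)$, this forces $\sigma_N\to\infty$. We prove this fact first, in Subsection~\ref{sec:div}.

\subsection{Strategy}

At a given time we have $\mu_n(x)\propto\rme^{\Psi(x)+\Phi(x)}$, where $\Psi$ depends on the past disorder and $\Phi$ on the future disorder. Suppose that $\sigma_N^2\le C\cW_N$, and observe the two fields from the position of the polymer, at a suitably chosen random time. A martingale decomposition shows that each field, taken alone, is absolutely continuous with respect to a field with stationary increments. We reach a contradiction in three steps.

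\begin{enumerate}
\item \emph{Upper deviations are cheap} (Section~\ref{sec:cheap}). A long segment of polymer can gain free energy $b$ with probability $\rme^{-o(b)}$.
\item \emph{The polymer lives in a single region} (Section~\ref{sec:loc}). By the first step, the polymer has few competitors. We deduce that its positions at distant times are nearly independent under $\mu$, and that $\sum_x\rme^{\Psi(x)+\Phi(x)}$ is dominated by a bounded neighbourhood of its position.
\item \emph{Rigidity} (Sections~\ref{sec:BKS}--\ref{sec:rigid}). Translating $\Phi$ against $\Psi$ produces a third function with stationary increments. An inequality between the three functions forces $\Psi+\Phi$ to be tight along a line, so it cannot be summable.
\end{enumerate}

Limits seen from the polymer were used by Bates and Chatterjee \cite{BC} to study the endpoint distribution. Other borrowed ideas are credited where they appear.

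\subsection{Concluding remarks}

Some assumption is needed for $d\ge3$, because in weak disorder $F_N$ converges a.s.\ to a non-constant limit. By \cite{JL}, the complement of weak disorder is the condition $p(q)<0$ for the \emph{uniform} law $q$. We expect this condition alone to suffice, but our proof needs it for all $q$. There is no such gap for $d\le2$.

Our argument is by compactness and gives no rate, so it does not identify the smallest $\eps=\eps_N$ that destroys correlations. We also do not prove that the limit laws of $\hat F_N$ are non-degenerate. This has no bearing on \eqref{eq:ns}.

\section{General setting and proof of noise sensitivity}\label{sec:setting}

\subsection{Preparation}

Fix $K>1$ with $K^{-1}\le\xi\le K$, and set $\zeta:=\xi-1$. Constants $c,C$ depend only on $d$, $\beta$ and the law of the disorder, unless stated otherwise, and $\asymp$ denotes equality up to such constants. We write $|\cdot|$ for the $\ell^1$ norm on $\Z^d$ and $\|\cdot\|_{\rm TV}$ for the total variation distance. Space-time points $v=(n,x)$ range over the group $\bbT:=\{(n,x):n+|x|\text{ even}\}$. We often drop the index $N$.

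The variables $\omega(n,\cdot)$ form the $n$-th \emph{layer}, and $\cF_{\le n}$, $\cF_{<n}$, $\cF_{>n}$ are generated by the corresponding layers. Define
\begin{gather*}
Z_{m,n}(x,y):=\E\Big[\prod_{j=m+1}^n\xi(j,S_j)\,\ind_{\{S_n=y\}}\,\Big|\,S_m=x\Big]\,,\\
\Psi_n(x):=\log Z_{0,n}(0,x)\,,\qquad \Phi_n(x):=\log\sum_yZ_{n,N}(x,y)\,.
\end{gather*}
Then $\mu_n(x)=\rme^{\Psi_n(x)+\Phi_n(x)-F}$, the field $\Psi_n$ is $\cF_{\le n}$-measurable, and $\Phi_n$ is $\cF_{>n}$-measurable and stationary in $x$. Under $\mu$ the path is a Markov chain, with transition probabilities
\begin{equation}\label{eq:pi}
\pi^{n,x}_m(y):=\mu(S_m=y\,|\,S_n=x)=Z_{n,m}(x,y)\,\rme^{\Phi_m(y)-\Phi_n(x)}\,,\qquad m>n\,.
\end{equation}
We denote by $\mu_{n,m}$ the law of $(S_n,S_m)$ under $\mu$.

To \emph{erase} a site or a layer means to replace its weights $\xi$ by $1$. Erasing $k$ layers changes any polymer probability by a factor at most $K^{2k}$, and modifying them changes it by a factor at most $K^{4k}$. If $X$ is the logarithm of a non-zero partition function over $\ell$ layers, the bounded differences inequality gives
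\begin{equation}\label{eq:conc}
\log\bbE\big[\rme^{\theta(X-\bbE[X])}\big]\le C\theta^2\ell\qquad\forall\theta\in\R\,.
\end{equation}

We will use twice the following observation. Let $\pi$ be the law of $(S_{m_1},\dots,S_{m_k})$, either under $\mu$ or under $\mu(\,\cdot\,|S_n=x)$ with $n<m_1$, and let $\pi_i$ be its marginals. Let $\pi_i^0$ be the $i$-th marginal when all layers $m_1,\dots,m_k$ are erased, and $\rho_i$ the $i$-th marginal when only layer $m_i$ is erased. Then
\begin{equation}\label{eq:erase}
\|\pi_i^0-\rho_i\|_{\rm TV}\le2K^{2k}\,\|\pi-\pi_1\otimes\dots\otimes\pi_k\|_{\rm TV}\,.
\end{equation}
Indeed, reweighting by $\prod_i\xi(m_i,\cdot)^{-1}$ and normalising is $2K^{2k}$-Lipschitz, and it maps $\bigotimes_i\pi_i$ to $\bigotimes_i\rho_i$.

Finally, for $v=(n,x)$ with $1\le n\le N$, we set
\[
m^-(v):=\bbE[\mu_n(x)\,|\,\cF_{\le n}]\,,\qquad m^+(v):=\bbE[\mu_n(x)\,|\,\cF_{>n}]\,.
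\]
For other values of $n$ we set $m^\pm(v)=\bar\mu(v)=0$.

\begin{lemma}[Variance bounds]\label{lem:var}
We have $\bbE[F\zeta(v)]\asymp\bar\mu(v)$ and
\begin{equation}\label{eq:var1}
\sum_v\bbE[m^\pm(v)^2]\le C\sigma^2\,.
\end{equation}
If $\cG$ is generated by all layers except $m_1,\dots,m_k\in\{1,\dots,N\}$, then
\begin{equation}\label{eq:var2}
\sum_{i=1}^k\bbE\Big[\big\|\,\bbE[\mu_{m_i}|\cG]\,\big\|_{\ell^2}^2\Big]\le C\sigma^2\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu$ be the probability of visiting $v=(n,x)$ when $v$ is erased, so that $\nu\asymp\mu_n(x)$. Then $F$ equals $\log(1+\nu\zeta(v))$ plus a term which does not depend on $\omega(v)$, and $\zeta\log(1+\nu\zeta)\asymp\nu\zeta^2$. Hence
\[
\bbE[F\zeta(v)\,|\,\cG_v]\asymp\bbE[\mu_n(x)\,|\,\cG_v]
\]
for any $\cG_v$ generated by layers other than the $n$-th. Take $\cG_v=\cF_{<n}$, or $\cG_v=\cF_{>n}$, or $\cG_v=\cG$ for $v$ in the layers $m_i$. In each case the subspaces $\{\zeta(v)H:H\in L^2(\cG_v)\}$ are orthogonal to each other and to the constants. The bounds follow from Bessel's inequality, because $m^-(v)\le K^4\bbE[\mu_n(x)|\cF_{<n}]$.
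\end{proof}

\subsection{Hypercontractivity}

Let $T^\eta$ be the noise operator, which acts on each variable by $H\mapsto\eta H+(1-\eta)\bbE[H]$. It is not hypercontractive for a general bounded law, but it is so on a suitable cone.

\begin{lemma}\label{lem:hyper}
Given $\eta\in(0,1)$ and $B>1$, choose $r\in(1,2)$ with $(r-1)B^{r-2}\ge\eta^2$. Let $H>0$ depend on finitely many variables, and suppose that modifying one variable changes $H$ by a factor at most $B$. Then $\|T^\eta H\|_2\le\|H\|_r$.
\end{lemma}

\begin{proof}
For one variable, normalise $\bbE[H]=1$, so that $H\le B$. Taylor's formula gives $\bbE[H^r]\ge1+\frac{r(r-1)}2B^{r-2}\Var[H]$. Hence $\|H\|_r^2\ge1+\eta^2\Var[H]=\|T^\eta H\|_2^2$.

In general, write $T^\eta=T_1T_2$, where $T_1$ acts on the first variable and $T_2$ on the others. The assumption is preserved by $T_2$ and by freezing variables. The one-variable case, Minkowski's inequality and induction then give
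\[
\|T_1T_2H\|_2\le\big\|\,\|T_2H\|_{L^r(1)}\big\|_{L^2(2)}\le\big\|\,\|T_2H\|_{L^2(2)}\big\|_{L^r(1)}\le\|H\|_r\,.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{th:ns} and Corollary~\ref{cor}}

We assume Theorem~\ref{th:BKS} and follow the scheme of \cite[Section~5]{CD}. Let $H=\varphi(\hat F_N)$. Order the relevant sites by increasing time, and let $D_v$ be the martingale differences of $H$ in this order. The Efron--Stein decomposition gives
\[
\Cov[H(\omega^\eps),H(\omega)]=\sum_v\|T^\eta D_v\|_2^2\,,\qquad\eta:=\sqrt{1-\eps}\,.
\]
Modifying $\omega(n,x)$ changes $F$ by at most $C\mu_n(x)$, hence $|D_v|\le Cm^-(v)/\sigma$. The operator $T^\eta$ preserves positivity, and each non-zero $m^-(v)$ satisfies the assumption of Lemma~\ref{lem:hyper} with $B=K^4$. Set $\alpha:=\frac2r-1>0$. Interpolation, H\"older's inequality and \eqref{eq:var1} yield
\[
\Cov[H(\omega^\eps),H(\omega)]\le\frac C{\sigma^2}\sum_v\|m^-(v)\|_1^{2\alpha}\,\|m^-(v)\|_2^{2(1-\alpha)}\le C\Big(\frac{\cW_N}{\sigma_N^2}\Big)^\alpha\longrightarrow0\,.
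\]
The bilinear form $(H,H')\mapsto\Cov[H(\omega^\eps),H'(\omega)]$ is symmetric and positive semi-definite. So \eqref{eq:ns+} follows by Cauchy--Schwarz, and \eqref{eq:ns} is a special case.

The same inequality gives $\Cov[\varphi(\hat F_N(\omega)),\psi(X_N(\omega^\eps))]\to0$. Since $\bbE[(X_N(\omega^\eps)-X_N(\omega))^2]=2\eps$, we obtain Corollary~\ref{cor} by letting $\eps\downarrow0$.\qed

\section{Upper deviations}\label{sec:cheap}

From now on Assumption~\ref{ass} is in force. It is used only through the results of this section.

\subsection{Fractional moments}

Fix a step law $q$, and let $Z_n^q(x)$ be the partition function from the origin to $(n,x)$. For $\theta\in(0,1]$, the sequence $\bbE[(Z^q_n)^\theta]$ is super-multiplicative by Jensen's inequality, while $\sum_x\bbE[Z^q_n(x)^\theta]$ is sub-multiplicative. Hence there is a number $p_\theta(q)$ such that, for all $n$,
\begin{equation}\label{eq:frac}
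\bbE[(Z^q_n)^\theta]\le\rme^{n\theta p_\theta(q)}\le\sum_x\bbE[Z_n^q(x)^\theta]\le(2n+1)^d\,\bbE[(Z^q_n)^\theta]\,.
\end{equation}
By Jensen's inequality and \eqref{eq:conc} we have $p\le p_\theta\le p+C\theta$. In particular $\bbE[\log Z_n^q]\le np(q)$. These bounds also show that $p_\theta$, and then $p$, are uniform limits of continuous functions of $q$.

\begin{proposition}[Strict inequality]\label{prop:strict}
For every $\theta\in(0,1]$ we have
\[
\delta_\theta:=\min_q\,\{p_\theta(q)-p(q)\}>0\,.
\]
\end{proposition}

The proof exploits the freedom to choose \emph{when} a rare favourable event occurs. It is inspired by Junk's lower bound on the critical moment in weak disorder \cite{J}. For $\theta=1$ and $d\le2$ it recovers the known fact that $p<0$ \cite{CV,L,JL2}.

\begin{proof}
By continuity we may fix $q$. Suppose that $p_\theta=p$ for some $\theta\in(0,1]$, and define
\begin{gather*}
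Y_n(x):=\rme^{-np}Z_n^q(x)\,,\qquad Y_n^*:=\max_{m\le n,\,x}Y_m(x)\,,\\
\theta_*:=\sup\{\theta>0:\ \bbE[Y_n(x)^\theta]\le1\ \ \forall n,x\}\,.
\end{gather*}
Then $\theta_*>0$ by \eqref{eq:frac}, and a finite supremum is attained. If $p<0$ then $\theta_*<1$, because $\sum_x\bbE[Y_n(x)]=\rme^{-np}$. If $p=0$ then $d\le2$, so the difference of two independent walks is recurrent. In this case $\bbE[(Z_n^q)^2]$ grows exponentially, being the partition function of a recurrent homogeneous pinning model with positive reward, and hence $\theta_*<2$. In this proof constants may depend on $q$ and on the exponents, but not on $T$, $t$ or $y$.

\smallskip\noindent\emph{Step 1: upper tail.} We claim that
\begin{equation}\label{eq:max}
\bbP(Y_n^*\ge r)\le r^{-\theta_*}\qquad\forall n\in\N,\ r>1\,.
\end{equation}
Restart the polymer at the first time that the level $r$ is reached, from a point where it is reached. Iterating, we get $\bbP(Y^*_{kn}\ge r^k)\ge\bbP(Y_n^*\ge r)^k$. Since $\bbE[(Y_{kn}^*)^{\theta_*}]$ grows at most polynomially in $k$, the claim follows.

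\smallskip\noindent\emph{Step 2: a nearly matching lower bound.} For any $\theta'>\theta_*$,
\begin{equation}\label{eq:CL}
\bbP\big(Y^*_{\lceil C\log y\rceil}\ge y\big)\ge c\,y^{-\theta'}\qquad\text{for all large }y\,.
\end{equation}
Indeed, choose $(n,x)$ with $\bbE[Y_n(x)^{\theta'}]>1$, and then $\theta''\in[\theta_*,\theta')$ with $\bbE[Y_n(x)^{\theta''}]=1$. The sequence $\log Y_{jn}(jx)$ dominates a random walk with bounded steps distributed as $\log Y_n(x)$. Under the exponential tilt of parameter $\theta''$ this walk has positive drift. With tilted probability at least $\frac12$ it therefore crosses $\log y$ within $C\log y$ steps, with bounded overshoot. Undoing the tilt gives \eqref{eq:CL}.

\smallskip\noindent\emph{Step 3: many starting points.} There are $\theta<\theta_*$ and $\gamma>0$ with the following property. For large $T$ and each $t\le T$ there is a set $D_t\subset\Z^d$ with $|D_t|\le CT^d$ and
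\[
\sum_{x\in D_t}\bbE[Y_t(x)^\theta]\ge\tfrac34\,,\qquad|D_t|^{\theta_*/\theta-1}\le CT^{1-4\gamma}\,.
\]
If $\theta_*\le1$, take $\theta$ close to $\theta_*$ and $D_t=\{|x|\le t\}$, and use \eqref{eq:frac} with $p_\theta\ge p$. If $\theta_*>1$, then $p=0$, $d\le2$ and $\theta_*<2$. In this case take $\theta=1$, and let $D_t$ be a ball of radius $C\sqrt T$ around the mean position of the walk.

Given $A>0$, let $G_t:=\{x\in D_t:Y_t(x)\ge T^{-A}\}$ on the event $\{Y_t^*<T^A\}$, and $G_t:=\emptyset$ otherwise. By \eqref{eq:max},
\[
\bbE\Big[\sum_{x\in D_t\setminus G_t}Y_t(x)^\theta\Big]\le CT^d\big(T^{-A\theta}+T^{-A(\theta_*-\theta)}\big)\,.
\]
Fix $A$ so large that this vanishes as $T\to\infty$. Then fix $\theta'>\theta_*$ such that $d(\theta'-\theta_*)/\theta$ and $2A(\theta'-\theta_*)$ are at most $\gamma$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
\bbE\Big[\sum_{x\in G_t}Y_t(x)^{\theta'}\Big]\ge c\,|D_t|^{1-\theta'/\theta}\ge c\,T^{-1+3\gamma}\,.
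\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.} Let $r=T^{2A}$ and $\ell=\lceil C\log T\rceil$, with $C$ large. Condition on $\cF_{\le t}$ and take $x\in G_t$. By \eqref{eq:CL}, the polymer restarted from $(t,x)$ reaches the level $r/Y_t(x)\in[T^A,T^{3A}]$ within $\ell$ steps with probability at least $c\,(Y_t(x)/r)^{\theta'}$. These lower bounds sum to at most $CT^{d-A\theta'}\le1$. The events are independent for $x$ in a given residue class modulo $(2\ell+1)\Z^d$. Choosing the best class and using \eqref{eq:holder}, we get
\[
\bbP\big(Y_t^*<T^A,\ Y^*_{t+\ell}\ge r\big)\ge c\,\ell^{-d}\,T^{-1+3\gamma}\,r^{-\theta'}\,.
\]
These events are disjoint as $t\le T$ runs over the multiples of $\ell$. Hence $\bbP(Y^*_{2T}\ge r)\ge c\,\ell^{-d-1}T^{2\gamma}r^{-\theta_*}$, which contradicts \eqref{eq:max} for large $T$.
\end{proof}

\subsection{Prescribed endpoints}

We return to the simple random walk. Let $R_\ell$ be the set of points it can reach in $\ell$ steps, and for $z\in R_\ell$ set $Z_\ell(z):=Z_{0,\ell}(0,z)$ and $g_\ell(z):=\bbE[\log Z_\ell(z)]$.

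\begin{proposition}[Cheap upper deviations]\label{prop:cheap}
For every $\eps\in(0,1)$ there is $\delta>0$ such that, for all large $\ell$ and all $z\in R_\ell$,
\[
\bbP\big(\log Z_\ell(z)\ge g_\ell(z)+\delta\ell\big)\ge\rme^{-\eps\delta\ell}\,.
\]
\end{proposition}

\begin{proof}
For $h\in\R^d$ let $q_h(e)\propto\rme^{h\cdot e}$ and $\Lambda(h):=p(q_h)+\log\E[\rme^{h\cdot S_1}]$. Fix $\ell,z$, and put $a:=g_\ell(z)/\ell$. The bound $\bbE[\log Z_\ell^{q_h}]\le\ell p(q_h)$ gives $\Lambda(h)\ge a+h\cdot z/\ell$.

Let $G^\theta_m(y):=\frac1\theta\log\bbE[Z_m(y)^\theta]$. By \eqref{eq:frac} and Proposition~\ref{prop:strict}, for $m\ge m_0(\theta)$,
\[
\max_{y\in R_m}\{G_m^\theta(y)+h\cdot y\}\ge m\big(\Lambda(h)+\tfrac12\delta_\theta\big)\ge m\big(a+\tfrac12\delta_\theta\big)+h\cdot\tfrac{mz}\ell\qquad\forall h\in\R^d\,.
\]
This bounds from below the concave envelope of $G_m^\theta$ at $mz/\ell$. So there is a probability vector $(t_y)_{y\in R_m}$ with
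\begin{equation}\label{eq:env}
\sum_yt_y\,y=\frac{mz}\ell\,,\qquad\sum_yt_y\,G^\theta_m(y)\ge m\big(a+\tfrac12\delta_\theta\big)\,.
\end{equation}
Take $\theta:=\eps/7$ and $\delta:=\delta_\theta/6$. We also apply \eqref{eq:env} with an exponent $\theta_1$ so small that $G_m^{\theta_1}\le g_m+\delta m$, see \eqref{eq:conc}. This gives a second vector $(t'_y)$, with the same mean, such that $\sum_yt_y'\,g_m(y)\ge m(a-\delta)$. The block length $m$ is now fixed and depends only on $\eps$.

Let $Q_y$ be the law with density proportional to $Z_m(y)^\theta$. Let $H_y$ be its relative entropy with respect to $\bbP$, and $E_y$ the mean of $\log Z_m(y)$ under $Q_y$. Then $E_y=G_m^\theta(y)+H_y/\theta$. Hence $\Gamma:=\frac1m\sum_yt_yE_y-a$ satisfies $\Gamma\ge3\delta$ and $\sum_yt_yH_y\le\theta m\Gamma$. Set $\tau:=3\delta/\Gamma\le1$.

We concatenate blocks of $m$ layers. For each displacement $y\in R_m$ we use $\lfloor\tau t_y\ell/m\rfloor$ blocks with disorder law $Q_y$ and $\lfloor(1-\tau)t'_y\ell/m\rfloor$ blocks with law $\bbP$. The remaining time is at most $2m|R_m|$, and $(\ell,z)$ can be reached in that time: the remaining displacement and time are the same non-negative combination of the pairs $(y,m)$, and parity is preserved.

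The resulting product law $Q$ has relative entropy $H\le3\theta\delta\ell$. Under $Q$, the variable $\log Z_\ell(z)$ dominates a sum of independent bounded terms with total mean at least $\ell(a+2\delta)-C_m$. By Chebyshev's inequality, the event in the statement has $Q$-probability at least $\frac12$ for large $\ell$. By the entropy inequality, its $\bbP$-probability is at least $\frac14\rme^{-2H}\ge\rme^{-\eps\delta\ell}$.
\end{proof}

\section{Localisation and decoupling}\label{sec:loc}

The sum $\cW_N$ may be dominated by points which the polymer is unlikely to visit. For this reason we study the polymer under a general class of weightings. We write $\Lim$ for the limit as $N\to\infty$ along a fixed free ultrafilter, which spares us from extracting subsequences.

\subsection{Regular weights}

Let $w=w_N:\bbT\to[0,\infty)$ vanish outside $1\le n\le N$ and satisfy $\sum_vw(v)\bar\mu(v)=1$. We define a probability $\bbQ$ on triples $(\omega,S,n)$ by
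\[
\EQ[H]:=\sum_{n=1}^N\bbE\,\E_\mu\big[w(n,S_n)\,H(\omega,S,n)\big]\,.
\]
Under $\bbQ$ the time $n$ is random. Given $(\omega,n,S_n)$, the path follows $\mu$ conditioned on $S_n$. We also introduce the $\cF_{\le n}$-measurable events
\[
\cB^{\ell,\eta}_{n,x}:=\big\{\exists z\in R_\ell:\ \log Z_{n-\ell,n}(x-z,x)>g_\ell(z)+\eta\ell\big\}\,,
\]
which satisfy, by \eqref{eq:conc},
\begin{equation}\label{eq:bad}
\bbP(\cB^{\ell,\eta}_{n,x})\le(2\ell+1)^d\,\rme^{-c\eta^2\ell}\,.
\end{equation}

\begin{definition}
The weights are \emph{regular} if
\begin{align}
&\Lim\sum_v\bar\mu(v)\,|w(v+u)-w(v)|=0&&\forall u\in\bbT\,,\label{eq:R1}\\
&\lim_{\ell\to\infty}\Lim\bbQ\big(\cB^{\ell,\eta}_{n,S_n}\big)=0&&\forall\eta>0\,.\label{eq:R2}
\end{align}
\end{definition}

By \eqref{eq:R1}, for fixed $j$ we have $\Lim\bbQ(j<n\le N-j)=1$, so we may ignore times near $0$ and $N$. Moreover, since $|S_{n+j}-S_n|\le j$, the total variation distance between the laws of $(\omega,S,n)$ and $(\omega,S,n+j)$ has $\Lim$ equal to zero. We call this property \emph{time invariance}.

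A random variable $X$, possibly depending on an extra parameter $L$, is called \emph{tight} if $\limsup_{L\to\infty}\Lim\bbQ(|X|>R)\to0$ as $R\to\infty$. It is called \emph{negligible} if this quantity vanishes for every $R>0$.

\subsection{Few competitors}

The next lemma says that being within a factor $\rme^{b}$ of the dominant weight is only $\rme^{o(b)}$ times more likely than being visited.

\begin{lemma}\label{lem:few}
Let the weights be regular. For every $\eps\in(0,1)$ and all large $b$, there are events $\cT_{n,x}\in\cF_{\le n}$ such that $\Lim\bbQ(\cT_{n,S_n})\ge1-\eps$ and
\[
\Lim\sum_{n,x}w(n,x)\,\bbE\big[\min\{1,\rme^b\mu_n(x)\}\,;\,\cT_{n,x}\big]\le\rme^{\eps b}\,.
\]
\end{lemma}

\begin{proof}
Take $\delta$ from Proposition~\ref{prop:cheap}, applied with $\eps/4$, and set $\ell:=\lceil3b/\delta\rceil$. Let $\cT_{n,x}$ be the complement of $\cB^{\ell,\delta/2}_{n,x}$ for $n>\ell$, and the empty event for $n\le\ell$. The first claim follows from \eqref{eq:R2}.

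Fix $(n,x)$ and $\omega\in\cT_{n,x}$. Choose $y$ with $\mu_{n-\ell,n}(y,x)\ge(2\ell+1)^{-d}\mu_n(x)$. Resample the disorder in the box $(n-\ell,n]\times\{z:|z-x|\le\ell\}$, and denote the new quantities by a prime. With conditional probability at least $\rme^{-\eps\delta\ell/4}$ we have $Z'_{n-\ell,n}(y,x)\ge\rme^{\delta\ell/2}Z_{n-\ell,n}(y,x)$.

On this event, for large $b$, the paths through $(n,x)$ have new total weight at least $\rme^b\mu_n(x)Z_N$. The paths with $|S_n-x|>2\ell$ avoid the box, so their total weight is still at most $Z_N$. Hence $\mu'(|S_n-x|\le2\ell)\ge\frac12\min\{1,\rme^b\mu_n(x)\}$. Since $\mu'$ has the same law as $\mu$, we obtain
\[
\bbE\big[\min\{1,\rme^b\mu_n(x)\}\,;\,\cT_{n,x}\big]\le2\,\rme^{\eps\delta\ell/4}\sum_{|z|\le2\ell}\bar\mu(n,x+z)\,.
\]
Multiply by $w(n,x)$ and sum. By \eqref{eq:R1}, the limit is at most $2\rme^{\eps\delta\ell/4}(4\ell+1)^d$, which is less than $\rme^{\eps b}$ for large $b$.
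\end{proof}

\subsection{Decoupling}

Define
\[
\Delta_L:=\|\mu_{n,n+L}-\mu_n\otimes\mu_{n+L}\|_{\rm TV}\,,\qquad\bar w_n(\omega):=\E_\mu[w(n,S_n)]\,.
\]

\begin{proposition}[Localisation and decoupling]\label{prop:loc}
For regular weights:
\begin{enumerate}
\item[(a)] $\log\mu_n(S_n)$ is tight;
\item[(b)] $\mu_n(\{y:|y-S_n|>L\})$ is negligible;
\item[(c)] $\Lim\sum_n\bbE\,\E_\mu|w(n,S_n)-\bar w_n|=0$;
\item[(d)] $\Delta_L$ is negligible.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:few} gives $\Lim\bbQ(\mu_n(S_n)\le\rme^{-b})\le\eps+\rme^{-(1-\eps)b}$, which proves (a). The main task is to show that
\begin{equation}\label{eq:dec}
\lim_{L\to\infty}\Lim\EQ\big[\|\pi^{n,S_n}_{n+L}-\mu_{n+L}\|_{\rm TV}\big]=0\,.
\end{equation}

For a probability $\rho$ on $\Z^d$ and a layer $m$, we introduce the test function
\[
\Theta(\rho,m):=\sum_y\frac{\rho(y)\,\zeta(m,y)}{1+\sum_{z\ne y}\rho(z)\,\zeta(m,z)}\,.
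\]
The denominators are at least $K^{-1}$, so $|\Theta|\le K^2$ and $\Theta$ is $C$-Lipschitz in $\rho$ for the total variation distance. For deterministic $\rho$ it has zero mean under $\bbP$. Given integers $0<u_1<\dots<u_k$, set $m_i:=n+u_i$. We use the notation $\pi,\pi_i,\pi_i^0,\rho_i$ of \eqref{eq:erase} for the chain started at $(n,x)$, with $x=S_n$ under $\bbQ$. Fix $\eta\in(0,1)$.

\smallskip\noindent\emph{Step 1: the test has small mean.} We claim that there is $k$ such that, for any $u_1,\dots,u_k$,
\begin{equation}\label{eq:small}
\Lim\EQ\Big[\frac1k\sum_{i=1}^k\Theta(\pi_i^0,m_i)\Big]\le C\eta\,.
\end{equation}
Fix $(n,x)$, and let $\cG$ be generated by all layers except $m_1,\dots,m_k$. The laws $\pi_i^0$ are $\cG$-measurable. So Hoeffding's inequality bounds the $\bbP(\,\cdot\,|\cG)$-probability of the event $A_{n,x}:=\{\sum_i\Theta(\pi_i^0,m_i)>\eta k\}$ by $\rme^{-c\eta^2k}$. If $\mu^0$ is the polymer measure with the $k$ layers erased, then
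\[
\mu_n(x)\le\min\{1,K^{2k}\mu_n^0(x)\}\le\min\{1,K^{4k}\mu_n(x)\}\,,
\]
and the middle term is $\cG$-measurable, as is $\cT_{n,x}$. Lemma~\ref{lem:few} with $b=4k\log K$ therefore gives
\[
\Lim\bbQ(A_{n,S_n})\le\eps+\rme^{-c\eta^2k}K^{4\eps k}\,.
\]
Choosing $\eps$ small and then $k$ large makes this at most $\eta$, which proves \eqref{eq:small}.

\smallskip\noindent\emph{Step 2: choice of the layers.} We use the entropy argument of Kaimanovich and Vershik \cite{KV}, see also \cite{BDKY}. Let $h(j)$ be the $\Lim$ of the $\bbQ$-mean of the Shannon entropy of $\pi^{n,S_n}_{n+j}$, so that $0\le h(j)\le d\log(2j+1)$. For $i<j$, consider the mutual information between the positions at times $n+i$ and $n+j$ of the chain started at $(n,S_n)$. By the Markov property and time invariance, its mean has limit $h(j)-h(j-i)\ge0$. The sum of these numbers over $i<j\le J$ is at most $id\log(2J+1)$, hence $\liminf_j\{h(j)-h(j-i)\}=0$.

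By the Markov property, the relative entropy of $\pi$ with respect to $\bigotimes_i\pi_i$ is the sum of the mutual informations of consecutive positions. Choosing $u_2,\dots,u_k$ in turn and using Pinsker's inequality, we can make $\Lim\EQ\|\pi-\bigotimes_i\pi_i\|_{\rm TV}$ as small as we wish. By \eqref{eq:erase} and \eqref{eq:small}, there is then an index $i$ with
\begin{equation}\label{eq:small2}
\Lim\EQ[\Theta(\rho_i,m_i)]\le C\eta\,.
\end{equation}

\smallskip\noindent\emph{Step 3: the test detects dependence.} Write $m=m_i$. For a site $(m,y)$, let $\nu$ be the polymer measure with this site erased, and set
\[
a_x:=\nu(S_m=y\,|\,S_n=x)\,,\qquad\bar a:=\sum_x\nu_n(x)\,a_x\,,\qquad\zeta:=\zeta(m,y)\,.
\]
For the chain started at $(n,x)$, the term of index $y$ in $\Theta(\rho_i,m)$ is exactly $a_x\zeta$. Thus
\[
\EQ[\Theta(\rho_i,m)]=\sum_{n,x,y}w(n,x)\,\bbE[\mu_n(x)\,a_x\,\zeta]\,.
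\]
Only terms with $|y-x|\le u_i$ contribute, so by \eqref{eq:R1} we may replace $w(n,x)$ by $w(m,y)$. Next,
\[
\mu_n(x)=\nu_n(x)\Big(1+\frac{(a_x-\bar a)\zeta}{1+\bar a\zeta}\Big)\,,\qquad
\pi^{n,x}_m(y)-\mu_m(y)=\frac{(1+\zeta)(a_x-\bar a)}{(1+a_x\zeta)(1+\bar a\zeta)}\,.
\]
Integrating first over $\zeta$, which is independent of $\nu$, we get
\begin{align*}
\sum_x\bbE[\mu_n(x)\,a_x\,\zeta]&=\bbE\Big[\frac{\zeta^2}{1+\bar a\zeta}\sum_x\nu_n(x)(a_x-\bar a)^2\Big]\\
&\ge c\,\bbE\Big[\sum_x\mu_n(x)\big(\pi^{n,x}_m(y)-\mu_m(y)\big)^2\Big]\,.
\end{align*}
When $\pi_m^{n,x}(y)>0$, put $D(x,y):=(1-\mu_m(y)/\pi_m^{n,x}(y))^+$. The last square is at least $\pi_m^{n,x}(y)\,\mu_m(y)\,D(x,y)^2$. Changing the weight back to $w(n,x)$, we deduce from \eqref{eq:small2} that
\[
\Lim\EQ\big[\mu_m(S_m)\,D(S_n,S_m)^2\big]\le C\eta\,.
\]
Since $\EQ[D(S_n,S_m)]=\EQ\|\pi_m^{n,S_n}-\mu_m\|_{\rm TV}$, time invariance gives, for every $t>0$,
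\[
\Lim\EQ\|\pi_m^{n,S_n}-\mu_m\|_{\rm TV}\le\Lim\bbQ(\mu_n(S_n)<t)+\sqrt{C\eta/t}\,.
\]
By (a), the right-hand side is small if we choose $t$ and then $\eta$ small. The distance on the left is non-increasing in $m$, since both laws evolve by the same kernels. This proves \eqref{eq:dec}.

\smallskip\noindent\emph{Step 4: conclusion.} The law $\pi^{n,S_n}_{n+L}$ is supported within distance $L$ of $S_n$. Hence $\mu_n(\{|y-S_n|>2L\})\le\|\pi^{n,S_n}_{n+L}-\mu_{n+L}\|_{\rm TV}$, and (b) follows. The sum in (c) is at most
\[
\sum_n\bbE\sum_{x,y}\mu_n(x)\,\mu_n(y)\,|w(n,x)-w(n,y)|\,.
\]
Pairs with $|x-y|\le L$ are controlled by \eqref{eq:R1}. The others contribute at most $2\EQ[\mu_n(\{|y-S_n|>L\})]$, so (c) follows from (b).

By (c), the law $\bbQ$ is asymptotically equal, in total variation, to $\bar w_n(\omega)\,\bbP(\mathrm d\omega)\,\mu^\omega(\mathrm dS)$. Since $\Delta_L=\sum_x\mu_n(x)\|\pi^{n,x}_{n+L}-\mu_{n+L}\|_{\rm TV}$, we obtain (d) from \eqref{eq:dec}.
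\end{proof}

\subsection{Divergence of the variance}\label{sec:div}

\begin{proposition}\label{prop:div}
We have $\sigma_N\to\infty$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Take $w=1/N$ for $1\le n\le N$, so that $n$ is uniform and independent of $(\omega,S)$. Condition \eqref{eq:R1} is clear. To check \eqref{eq:R2}, fix $\eps>0$ and a residue class of times modulo $\ell$, which has $M=N/\ell+O(1)$ elements in $[1,N]$. There are at most $(2\ell+1)^{dM}$ possible sequences of positions at these times. Along each sequence the events $\cB^{\ell,\eta}$ are independent. By \eqref{eq:bad}, the probability that some path meets more than $\eps M$ of them is at most
\[
\big\{2(2\ell+1)^{2d}\,\rme^{-c\eps\eta^2\ell}\big\}^M\,,
\]
which vanishes as $N\to\infty$ if $\ell$ is large. Thus the weights are regular.

Fix $k$ and set $m_i:=n+iL$. We apply \eqref{eq:erase} to the law $\pi$ of $(S_{m_1},\dots,S_{m_k})$ under $\mu$. By the Markov property,
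\[
\Big\|\pi-\bigotimes_i\pi_i\Big\|_{\rm TV}\le\sum_{i<k}\|\mu_{m_i,m_{i+1}}-\mu_{m_i}\otimes\mu_{m_{i+1}}\|_{\rm TV}\,.
\]
By Proposition~\ref{prop:loc}(d), the errors $r_i:=\|\pi_i^0-\rho_i\|_{\ell^1}$ are therefore negligible. Let $\cG$ be as in \eqref{eq:var2}. Since $\pi_i^0$ is $\cG$-measurable and $K^{-2}\rho_i\le\mu_{m_i}\le K^2\rho_i$, we have for each $n$
\[
\bbE\big\|\,\bbE[\mu_{m_i}|\cG]\,\big\|_{\ell^2}\ge K^{-4}\,\bbE\|\mu_{m_i}\|_{\ell^2}-2\,\bbE[r_i]\,.
\]
We average over $n$ and take $L$ large. By Proposition~\ref{prop:loc}(a), the limit of the right-hand side is at least a positive constant which does not depend on $k$. Then \eqref{eq:var2} gives $\Lim\sigma_N^2\ge ck$. As $k$ and the ultrafilter are arbitrary, $\sigma_N\to\infty$.
\end{proof}

\section{Proof of the BKS criterion}\label{sec:BKS}

In this section we prove Theorem~\ref{th:BKS}. We argue by contradiction and assume that
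\begin{equation}\label{eq:absurd}
\sigma_N^2\le C_0\,\cW_N
\end{equation}
for infinitely many $N$. We choose an ultrafilter supported on these $N$, and we allow constants to depend on $C_0$.

\subsection{Preparation}

The contradiction will come from the following lemma, proved in Section~\ref{sec:rigid}. For $f:\Z\to\R$ with $f(0)=0$, set $\tau f:=f(\cdot+1)-f(1)$. We call a random function \emph{typical} if its law is absolutely continuous with respect to a $\tau$-invariant probability.

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $f_1,f_2,f_3$ be typical random functions on a common probability space. Assume that, almost surely, $f_2(x)/x$ has a finite limit as $|x|\to\infty$, and
\begin{equation}\label{eq:kappa}
\kappa:=\sup\{f_1(x_1)+f_2(x_2)+f_3(x_3):\ x_1+x_2+x_3=0\}<\infty\,.
\end{equation}
Then the family of random variables $(f_1(x)+f_2(-x))_{x\in\Z}$ is tight.
\end{lemma}

\subsection{Choice of the weights}

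Let $\chi(v):=\bbE[F\zeta(v)]$, so that $\chi\asymp\bar\mu$ by Lemma~\ref{lem:var}. We define
\[
w:=\frac{\chi}{\sum_v\chi(v)\bar\mu(v)}\,,\qquad\varrho:=\frac{w^2}{\|w\|_{\ell^2}^2}\,,
\]
and we note that $\|w\|_{\ell^2}\asymp\cW_N^{-1/2}$.

\begin{lemma}\label{lem:w}
These weights are regular, and $\Lim\|\varrho(\cdot+u)-\varrho\|_{\ell^1}=0$ for all $u\in\bbT$. If the variables $H_{n,x}\ge0$ are all $\cF_{\le n}$-measurable, or all $\cF_{>n}$-measurable, then
\begin{equation}\label{eq:ac}
\EQ[H_{n,S_n}]\le C\Big(\sum_v\varrho(v)\,\bbE[H_v^2]\Big)^{1/2}\,.
\end{equation}
\end{lemma}

\begin{proof}
The left-hand side of \eqref{eq:ac} equals $\sum_vw(v)\bbE[m^\pm(v)H_v]$. The bound follows from Cauchy--Schwarz, \eqref{eq:var1} and \eqref{eq:absurd}. Together with \eqref{eq:bad}, it implies \eqref{eq:R2}.

For the remaining claims it suffices to show that $\Lim\|\chi(\cdot-u)-\chi\|_{\ell^2}/\|\chi\|_{\ell^2}=0$. We may take $u=(1,e)$ with $|e|=1$, since these points generate $\bbT$. Let $F^u$ be the free energy of the polymer of length $N$ started at $u$, and set $G:=F-F^u$. We have $F^u\le F_{N+1}+C$ and $F_{N+1}\le F+C$, so $G\ge-C$. As $G$ has zero mean, $\bbE|G|\le C$. Also $\|G\|_2\le2\sigma$.

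For any $X=\sum_vb_v\zeta(v)$ with $\|b\|_{\ell^2}=1$ we have $\bbE[X^4]\le C$, hence
\[
\bbE[GX]\le\sqrt\sigma\;\bbE|G|+\frac{\bbE[|G|X^2]}{\sqrt\sigma}\le C\sqrt\sigma\,.
\]
Since $\bbE[G\zeta(v)]=\chi(v)-\chi(v-u)$, this means that $\|\chi(\cdot-u)-\chi\|_{\ell^2}\le C\sqrt\sigma$. On the other hand $\|\chi\|_{\ell^2}\ge c\sigma$ by \eqref{eq:absurd}, and $\sigma\to\infty$ by Proposition~\ref{prop:div}.
\end{proof}

\subsection{The fields seen from the polymer}

For $y\in\Z^d$ with $|y|$ even, define
\[
f(y):=\Psi_n(S_n+y)-\Psi_n(S_n)\,,\qquad g(y):=\Phi_n(S_n+y)-\Phi_n(S_n)\,.
\]

\begin{lemma}\label{lem:tight}
For each $y$, the variables $f(y)$, $g(y)$ and $\log\mu_n(S_n+y)$ are tight under $\bbQ$.
\end{lemma}

\begin{proof}
For $|e|=1$ and $n<N$, the difference $\Phi_n(x)-\Phi_{n+1}(x+e)$ is at least $-C$, and its mean is $\bbE[F_{N-n}]-\bbE[F_{N-n-1}]\le C$. It is therefore bounded in $L^1(\bbP)$. Chaining such differences, we get
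\begin{equation}\label{eq:L1}
\bbE\,|\Phi_{n+j}(x+z)-\Phi_n(x)|\le C_{j,z}\qquad\text{for }(j,z)\in\bbT,\ j\ge0,\ n+j\le N\,.
\end{equation}
By \eqref{eq:ac}, these increments are tight under $\bbQ$ at $x=S_n$. Hence $g(y)$ is tight and, by \eqref{eq:pi}, so is $\log\pi^{n,S_n}_{n+j}(S_n+z)$ for each fixed $j$ and $z\in R_j$.

The number of steps equal to $e$ during $(n,n+j]$ differs from $\sum_{m=n}^{n+j-1}\pi^{m,S_m}_{m+1}(S_m+e)$ by a martingale with variance at most $j$. By time invariance and the tightness just proved, for each $\eps>0$ there is $a>0$ such that this sum is at least $aj$ with limiting probability at least $1-\eps$, for every $j$. Applying this to $e=\pm e_1$, we see that $|S_{n+j}-S_n|\le j-|y|$ with limiting probability close to one when $j$ is large. On this event
\[
\mu_{n+j}(S_{n+j}+y)\ge\mu_n(S_n)\,\min_{z\in R_j}\pi^{n,S_n}_{n+j}(S_n+z)\,.
\]
By Proposition~\ref{prop:loc}(a) and time invariance, $\log\mu_n(S_n+y)$ is tight. Finally $f(y)=\log\mu_n(S_n+y)-\log\mu_n(S_n)-g(y)$.
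\end{proof}

Let $(\mathsf f,\mathsf g)$ be a pair of real random fields whose law is the $\Lim$ of the law of $(f,g)$. Put $\bs:=2e_1$ and
\[
\Sigma(j):=\sum_y\rme^{\mathsf f(y)+\mathsf g(y+j\bs)}\,,\qquad j\in\Z\,.
\]
Since $\sum_y\rme^{f(y)+g(y)}=1/\mu_n(S_n)$ is tight, we have
\begin{equation}\label{eq:summable}
\Sigma(0)<\infty\qquad\text{a.s.}
\end{equation}

\subsection{Translating the future}

Translating the whole future disorder preserves $\bbP$, but its effect on $\bbQ$ is hard to control. We translate only a slab of $L$ layers, and then send its far boundary to infinity. This resembles the classical proofs that one-dimensional Gibbs measures do not break symmetries, see e.g.\ \cite{BLP}.

\begin{lemma}\label{lem:shift}
Almost surely $\Sigma(j)<\infty$ for all $j$, and the law of $j\mapsto\log(\Sigma(j)/\Sigma(0))$ is $\tau$-invariant.
\end{lemma}

\begin{proof}
Define $\omega'=\vartheta_n\omega$ by $\omega'(m,y):=\omega(m,y+\bs)$ for $n<m\le n+L$, the other layers being unchanged. The maps $\vartheta_n^{\pm1}$ preserve $\bbP$ and change polymer probabilities by a factor at most $K^{4L}$. Hence
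\[
|\bar w_n(\vartheta_n^{\pm1}\omega)-\bar w_n(\omega)|\le K^{4L}\,\E_\mu|w(n,S_n)-\bar w_n(\omega)|\,.
\]
Denote by a prime the quantities associated with $\omega'$, and sample a path $S'$ from $\mu'$, conditionally independent of $S$. By Proposition~\ref{prop:loc}(c), for each fixed $L$ the triple $(\omega',S',n)$ has asymptotically the law $\bbQ$, in total variation. The same holds with $\vartheta_n^{-1}$ in place of $\vartheta_n$.

Write $x=S_n$ and $z=S_{n+L}$. We have $\Psi'_n=\Psi_n$, $\Phi'_{n+L}=\Phi_{n+L}$ and
\begin{equation}\label{eq:slab}
Z'_{n,n+L}(\,\cdot-\bs,z-\bs)=Z_{n,n+L}(\,\cdot\,,z)\,.
\end{equation}
Consequently
\begin{equation}\label{eq:transplant}
\begin{split}
\log\mu'_{n,n+L}(x-\bs,z-\bs)={}&\log\mu_{n,n+L}(x,z)+f(-\bs)\\
&+\{\Phi_{n+L}(z-\bs)-\Phi_{n+L}(z)\}+F-F'\,.
\end{split}
\end{equation}
The first three terms on the right are tight, by Proposition~\ref{prop:loc}(a),(d), Lemma~\ref{lem:tight} and time invariance. The left-hand side is non-positive, so $(F-F')^+$ is tight. By the same argument $(F(\omega)-F(\vartheta_n^{-1}\omega))^+$ is tight. Evaluating the latter variable at $\omega'$, we find that $(F'-F)^+$ is tight too. Hence the left-hand side of \eqref{eq:transplant} is tight.

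In particular, $\log\mu'_n(x-\bs)$ and $\log\mu'_{n+L}(z-\bs)$ are tight. Proposition~\ref{prop:loc}(b) for $(\omega',S')$ then shows that $Y:=S'_n-S_n$ is tight. By Lemma~\ref{lem:tight}, so is $\log\mu'_n(x+y)$ for each fixed $y$.

We now use the identity
\[
\frac{\mu_{n,n+L}(a,b)}{\mu_n(a)\,\mu_{n+L}(b)}=Z_{n,n+L}(a,b)\,\rme^{F-\Phi_n(a)-\Psi_{n+L}(b)}\,.
\]
By Proposition~\ref{prop:loc}(d), the logarithm of the left-hand side is negligible whenever $\log\mu_n(a)$ and $\log\mu_{n+L}(b)$ are tight. We apply this to $\omega$ with $(a,b)=(x+y+\bs,z)$, and to $\omega'$ with $(a,b)=(x+y,z-\bs)$. The two point-to-point partition functions coincide by \eqref{eq:slab}. Therefore
\[
\Phi'_n(x+y)-\Phi_n(x+y+\bs)
\]
equals a quantity which does not depend on $y$, up to a negligible error.

Take the $\Lim$ of the law of $(f,g,f',g',Y)$, and then let $L\to\infty$ along a subsequence. We obtain a coupling of $(\mathsf f,\mathsf g)$ with a copy $(\mathsf f',\mathsf g')$ and a point $Y\in\Z^d$ such that
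\[
\mathsf f'(y)=\mathsf f(Y+y)-\mathsf f(Y)\,,\qquad\mathsf g'(y)=\mathsf g(Y+y+\bs)-\mathsf g(Y+\bs)\,.
\]
Thus $\Sigma'(j)=\rme^{-\mathsf f(Y)-\mathsf g(Y+\bs)}\,\Sigma(j+1)$ for all $j$. It follows that $\Sigma(j)$ is a.s.\ finite if and only if $\Sigma(j+1)$ is, so all are finite by \eqref{eq:summable}. Moreover $\Sigma'(j)/\Sigma'(0)=\Sigma(j+1)/\Sigma(1)$, which is the claimed invariance.
\end{proof}

\subsection{Proof of Theorem~\ref{th:BKS}}

We apply Lemma~\ref{lem:rigid} to
\[
f_1(j):=\mathsf f(j\bs)\,,\qquad f_2(j):=\mathsf g(-j\bs)\,,\qquad f_3(j):=-\log\frac{\Sigma(j)}{\Sigma(0)}\,.
\]
Bounding $\Sigma(j)$ from below by its term $y=i\bs$, we get $f_1(i)+f_2(-i-j)+f_3(j)\le\log\Sigma(0)$. So \eqref{eq:kappa} holds. The function $f_3$ is typical by Lemma~\ref{lem:shift}.

To treat $f_1$, choose $(n,x)$ with law $\varrho$, independently of $\omega$. Consider the sequence of increments of $j\mapsto\Psi_n(x+j\bs)$ as an element of the compact space $[-\infty,\infty]^\Z$, with the convention that the increment between two values $-\infty$ is zero. Let $P_1$ be the $\Lim$ of its law. By Lemma~\ref{lem:w}, $P_1$ is shift invariant. Applying \eqref{eq:ac} to continuous functions and passing to the limit, we see that the increments of $f_1$ have a law absolutely continuous with respect to $P_1$. They are a.s.\ finite, so we may condition $P_1$ on the invariant set $\R^\Z$. Hence $f_1$ is typical.

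The same argument, applied to $\Phi_n$, shows that $f_2$ is typical. In this case the invariant law has integrable increments, by \eqref{eq:L1} and Fatou's lemma. Birkhoff's theorem then shows that $f_2(j)/j$ converges a.s.\ to a finite limit as $|j|\to\infty$.

By Lemma~\ref{lem:rigid}, the variables $\mathsf f(j\bs)+\mathsf g(j\bs)$, $j\in\Z$, form a tight family. But by \eqref{eq:summable} they tend a.s.\ to $-\infty$ as $|j|\to\infty$. This contradiction completes the proof.\qed

\section{The rigidity lemma}\label{sec:rigid}

It remains to prove Lemma~\ref{lem:rigid}. The idea is to measure how far $f_i(0)$ lies from a monotone fit of $f_i$. This residual has nearly zero mean, because $f_i$ is typical. By \eqref{eq:kappa}, the residuals of any two of the functions have a nearly non-negative sum. With three functions, all the residuals must then nearly vanish.

\subsection{Monotone regression}

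The facts in this subsection are classical \cite{RWD}, and we include their short proofs. Fix $s>0$, a finite interval $I\subset\Z$ and a function $G:\Z\to\R$. Let $u=u_I[G]$ be the unique minimiser of $\sum_{x\in I}\log\cosh\frac{G(x)-u(x)}s$ among non-increasing functions on $I$. Define the residual
\[
r_I(x):=\tanh\frac{G(x)-u(x)}s\,.
\]
A \emph{block} is a maximal interval on which $u$ is constant. Adding a small constant to $u$ on $\{y\le x\}$ shows that $\sum_{y\in I,\,y\le x}r_I(y)\le0$, with equality when $x$ is the right end of a block. In particular
\begin{equation}\label{eq:sum0}
\sum_{x\in I}r_I(x)=0\,,
\end{equation}
and on each block $[a,b]$ we have $G(a)\le u(a)=u(b)\le G(b)$. Applying this to consecutive blocks gives $|u(x+1)-u(x)|\le|G(x+1)-G(x)|$, whence
\begin{equation}\label{eq:lip}
|r_I(x+1)-r_I(x)|\le\frac2s\,|G(x+1)-G(x)|\,.
\end{equation}

Let $m_{a,b}$ be the solution $m$ of $\sum_{x=a}^b\tanh\frac{G(x)-m}s=0$. If $0\in I$ and $[a_*,b_*]$ is the block containing $0$, the inequalities on partial sums and the monotonicity of $u$ give
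\begin{equation}\label{eq:saddle}
m_{a_*,b}\le u(0)=m_{a_*,b_*}\le m_{a,b_*}\qquad\text{for all }a\le0\le b\text{ in }I\,.
\end{equation}
Thus $u(0)=\min_{a\le0}\max_{b\ge0}m_{a,b}$, which is non-decreasing in $G$. The map $G\mapsto u$ also commutes with adding constants, and $u_I[-G(-\,\cdot)](0)=-u_{-I}[G](0)$.

Finally, suppose that $G(x)\to\mp\infty$ as $x\to\pm\infty$. Only finitely many pairs $a\le0\le b$ satisfy $G(a)\le G(b)$, so the block of $0$ lies in a finite interval $I_0$ which does not depend on $I$. Using \eqref{eq:saddle} for two intervals containing $I_0$, we find that
\begin{equation}\label{eq:stab}
u_I[G](0)\text{ takes the same value for all }I\supset I_0\,.
\end{equation}

\subsection{Proof of Lemma~\ref{lem:rigid}}

\emph{Step 1: removing the slope.} Let $\bar h$ be the limit of $f_2(x)/x$, and define
\[
h^+(f):=\limsup_{x\to+\infty}\frac{f(x)}x\,,\qquad h^-(f):=\liminf_{x\to-\infty}\frac{f(x)}x\,.
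\]
For $i=1,3$ we have $f_i(x)\le\kappa-f_2(-x)$, hence $h^+(f_i)\le\bar h\le h^-(f_i)$. Under a $\tau$-invariant law the event $\{h^+<h^-\}$ has probability zero. Otherwise, for some rational $a$ and on an invariant event of positive probability, $f(x)-ax$ would tend to $-\infty$ at both ends, and its leftmost maximiser would have a translation invariant law on $\Z$.

Therefore $h^+(f_i)=\bar h$ a.s.\ for all $i$. The map $f\mapsto f-h^+(f)\,\mathrm{id}$ commutes with $\tau$, so the functions $f_i(x)-\bar hx$ are typical. This subtraction changes neither $\kappa$ nor $f_1(x)+f_2(-x)$. We may thus assume that $f_2(x)=o(|x|)$.

\smallskip\noindent\emph{Step 2: nearly invariant functions.} Let $P_i$ be a $\tau$-invariant law dominating the law of $f_i$, with density $\psi_i$. We replace $P_i$ by its product with the conditional expectation of $\psi_i$ given the invariant $\sigma$-algebra. Then the ergodic averages of the new density converge to $1$ in $L^1(P_i)$. Consequently, for any sequence of functions $H_k$ with $|H_k|\le1$,
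\begin{equation}\label{eq:transfer}
H_k\circ\tau-H_k\to0\ \text{ in }P_i\text{-probability}\quad\Longrightarrow\quad\bbE[H_k(f_i)]-\E_{P_i}[H_k]\to0\,.
\end{equation}

Given $h\in(0,1]$ and $I\ni0$, let $T_I(f):=r_I(0)$ be the residual of $G(x)=f(x)-hx$. We take $I$ uniformly at random among the $M$ intervals of length $M$ containing $0$, independently of everything else, with $M\ge s$. Note that $-I$ has the same law as $I$. We write $\eps(s)$ for any quantity which vanishes as $s\to\infty$, \emph{uniformly in $h$ and $M\ge s$}.

By \eqref{eq:lip}, the averages over $I$ of $T_I$ and of $|T_I|$ change by at most $2/M+2(|f(1)|+1)/s$ under $\tau$. By \eqref{eq:sum0} and invariance, $\E_{P_i}[T_I]=0$. So \eqref{eq:transfer} gives
\begin{equation}\label{eq:mean0}
\big|\bbE[T_I(f_i)]\big|\le\eps(s)\,,\qquad\E_{P_i}|T_I|\le\bbE|T_I(f_i)|+\eps(s)\,.
\end{equation}

\smallskip\noindent\emph{Step 3: the residuals are small.} Set $G_i(x):=f_i(x)-hx$. For $i\ne j$, \eqref{eq:kappa} gives $G_i(x)\le\kappa-G_j(-x)$. Hence $u_I[G_i](0)+u_{-I}[G_j](0)\le\kappa$. Since $G_i(0)=G_j(0)=0$, this implies
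\[
T_I(f_i)+T_{-I}(f_j)\ge-\min\{2,\kappa/s\}\,.
\]
The left-hand side has mean at most $\eps(s)$ by \eqref{eq:mean0}, and so
\begin{equation}\label{eq:pair}
\bbE\big|T_I(f_i)+T_{-I}(f_j)\big|\le\eps(s)\qquad\text{for all }i\ne j\,.
\end{equation}
We now use all three functions:
\begin{align*}
T_I(f_2)+T_{-I}(f_2)={}&\{T_I(f_2)+T_{-I}(f_1)\}-\{T_{-I}(f_1)+T_I(f_3)\}\\
&+\{T_I(f_3)+T_{-I}(f_2)\}\,.
\end{align*}
Thus $\bbE|T_I(f_2)+T_{-I}(f_2)|\le\eps(s)$. Since $h>0$ and $f_2(x)=o(|x|)$, we can apply \eqref{eq:stab} to $G_2$. It shows that $T_I(f_2)=T_{-I}(f_2)$ with probability tending to one as $M\to\infty$. Combining this with \eqref{eq:pair} and \eqref{eq:mean0}, we obtain
\[
\limsup_{M\to\infty}\E_{P_i}|T_I|\le\eps(s)\qquad\text{for }i=1,2\,.
\]

\smallskip\noindent\emph{Step 4: conclusion.} Fix $x>0$ and $i\in\{1,2\}$. By invariance, $\E_{P_i}[|r_I(x)|;\,x\in I]\le\E_{P_i}|T_I|$, and $x\in I$ with probability tending to one as $M\to\infty$. If both $|r_I(0)|$ and $|r_I(x)|$ are at most $\tanh1$, then
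\[
f(x)-hx\le u(x)+s\le u(0)+s\le2s\,.
\]
Hence $P_i(f(x)>hx+2s)\le\eps(s)$. Letting $h\downarrow0$, we get $\sup_{x>0}P_i(f(x)>2s)\le\eps(s)$.

Steps 2--4 apply equally to the reflected functions $f_i(-\,\cdot)$, which gives the same bound for $x<0$. Under $P_i$, the variable $f(x)$ has the law of $-f(-x)$. So $(f(x))_{x\in\Z}$ is tight under $P_1$ and under $P_2$. By absolute continuity, $(f_1(x))_x$ and $(f_2(x))_x$ are tight, and the lemma follows.\qed

\end{document}
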